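\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bF{\mathbf F}
\def\bZ{\mathbf Z}
\def\bP{\mathbf P}
\def\bH{\mathbf H}
\def\bg{\mathbf g}
\def\ba{\mathbf a}
\def\bc{\mathbf c}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\ox{\otimes}
\def\la{\langle}
\def\ra{\rangle}
\def\chtheta{\check\theta}

\begin{document}

\title[The Verlinde formula in positive characteristic]{The Verlinde Formula in Positive Characteristic: Symplectic Groups and Torsion Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

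\begin{abstract}
We determine the simple simply connected groups for which the Verlinde formula is valid in every characteristic. For symplectic groups we prove the formula, and the vanishing of higher cohomology, on every smooth pointed curve in every characteristic. The same proof covers special linear groups. For all other groups both statements fail at every torsion prime. Our starting point is a version with divided powers of the Feingold--Fredenhagen formula for fusion coefficients \cite{FF}.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The fusion rules of an affine Kac-Moody algebra count generalized theta functions, that is, sections of line bundles on moduli stacks of parabolic $G$-bundles on a complex curve. This is the Verlinde formula \cite{Ve}, established in \cite{TUY,BL,Fa1,KNR,Pa,LS}. Teleman \cite{Te1} showed that the same line bundles have no higher cohomology. The stacks and their line bundles exist in every characteristic \cite{Fa2}, so it is natural to ask whether these two theorems remain true there. The tools of the complex proofs, such as complete reducibility, flat connections and Hodge theory, do not answer this question.

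The first result is due to Mehta and Ramadas \cite{MR}. They proved Frobenius splitting in rank two for a generic curve, away from small primes, and deduced a Verlinde formula. Sun and Zhou \cite{SZ} extended the splitting to rank $n$, for a generic curve and $p>3n$. For symplectic and orthogonal bundles, Wang and Wen \cite{WW} proved that the complex moduli spaces are of globally $F$-regular type, which gives no information about a specified prime. Faltings \cite{Fa3} constructed canonical theta divisors in positive characteristic, and the Hitchin connection was constructed for most primes in \cite{BBMP}. To our knowledge, the literature contains neither a proof of the formula for all curves and primes for a group of rank greater than one, nor a counterexample.

We show that the formula holds in every characteristic if and only if $G$ is of type $A$ or $C$. Our main concerns are the symplectic groups, for which we prove it on every curve, and the groups outside these two series, for which we disprove it at every torsion prime. Type $A$ is carried along because it needs no extra work. We do not decide what happens for the remaining groups at primes which are not torsion primes.

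The idea we use comes from Feingold and Fredenhagen \cite{FF}, who proved a conjecture of Walton \cite{Wa} by refining the proof of the tensor product theorem of \cite{PRV}. In their description a three-point coupling is a single weight vector, and the level enters only through the copy of $sl_2$ attached to the highest root. We realize that $sl_2$ as a projective line in the moduli stack, which makes sense over any field. The pole order along this line gives the counterexamples. The fact that $\cO(-1)$ has no cohomology on the same line starts the induction which proves the positive result. That induction also borrows the use of bundles with a section from Thaddeus \cite{Th} and Laumon \cite{La}, and the weight estimates for local cohomology from Teleman \cite{Te2}.

The paper is arranged as follows. Section two defines the Verlinde numbers. Section three collects facts about complexes, and section four fixes notation for moduli stacks and lattice chains. In section five we recall the formula of \cite{FF} and extend it to all characteristics. In section six we state the main theorem and two corollaries, look at the case of $SL_2$, and give the counterexamples. Section seven proves a vanishing lemma at level $-1$, and section eight studies the stack of bundles with a section. These are combined in section nine to complete the proof.

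\section{Definition of the Verlinde Numbers}

Let $G$ be a split simple simply connected group of rank $r$ with Lie algebra $\bg$, simple roots $\alpha_1,\dots,\alpha_r$, simple coroots $h_1,\dots,h_r$ and fundamental weights $\lambda_1,\dots,\lambda_r$. Write the coroot of the highest root $\theta$ as
$$h_\theta=\sum_{i=1}^r\chtheta_i h_i .$$
A prime is a \emph{torsion prime} of $G$ if it divides some $\chtheta_i$. In types $A$ and $C$ all $\chtheta_i$ equal $1$, so there are none. The torsion primes are $2$ for $B_r$ $(r\geq3)$, $D_r$ $(r\geq4)$ and $G_2$; they are $2,3$ for $F_4$, $E_6$ and $E_7$; and they are $2,3,5$ for $E_8$.

For $k\geq0$ let $P_k^+$ be the set of dominant weights $\lambda$ with $\lambda(h_\theta)\leq k$, and let $\lambda^*$ denote the dual weight. The level $k$ fusion algebra of the complex affine algebra has a basis $[\lambda]$, $\lambda\in P_k^+$, with structure constants $N^{(k)\nu}_{\lambda,\mu}$. Given a finite family $\vec\mu=(\mu_x)_{x\in S}$ in $P_k^+$ and $g\geq0$, the \emph{Verlinde number} $N_g^{(k)}(\vec\mu)$ is the coefficient of $[0]$ in
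\begin{equation}\label{verlinde}
\prod_{x\in S}[\mu_x]\cdot\Big(\sum_{\nu\in P_k^+}[\nu][\nu^*]\Big)^g .
\end{equation}
In particular, $N_0^{(k)}(\mu,\lambda,\nu^*)=N^{(k)\nu}_{\lambda,\mu}$.

\section{Background and Notation for Complexes}

Throughout, $R$ is a Noetherian ring and $C$ is a smooth projective curve over $R$ with geometrically connected fibres. Our stacks are smooth over $R$, and codimension is measured in the fibres. If $\cV$ is a coherent sheaf on $C\times\cY$ which is flat over the stack $\cY$, we write $\bH(\cV)$ for its derived direct image on $\cY$. It is represented by the \v Cech complex of any finite affine cover of $C$. On a quasi-compact open substack it is also represented by a complex $V^0\to V^1$ of vector bundles.

Let $F^b$ be either the divided power functor $\Gamma^b$ or the symmetric power functor $S^b$, and let $V$ be a bounded complex of flat sheaves in nonnegative degrees. We define $F^b(V)$ by applying $F^b$ termwise to the cosimplicial sheaf which corresponds to $V$ under the Dold--Kan equivalence. The following properties are standard; see \cite{DP} and \cite[I.4]{Il} for their simplicial duals.
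\begin{itemize}
\item[(F1)] $F^b$ preserves quasi-isomorphisms and commutes with base change. If $V$ is a complex of vector bundles in degrees $0,1$, then $F^b(V)$ is represented by a complex of vector bundles in degrees $0,\dots,b$. On a vector bundle in degree $0$ it has its usual meaning.
\item[(F2)] An exact sequence $0\to V'\to V\to V''\to0$ gives a filtration of $F^b(V)$ with quotients $F^i(V')\ox F^{b-i}(V'')$.
\item[(F3)] $\Gamma^b(V^0\to V^1)$ is quasi-isomorphic to the Koszul complex
$$\Gamma^bV^0\to\Gamma^{b-1}V^0\ox V^1\to\cdots\to\Lambda^bV^1 .$$
\end{itemize}

The next lemma is the geometric construction of the Eagon--Northcott complex \cite{EN}. A general derived form appears in \cite{Ji}.

\begin{lemma}\label{ENlemma}
Let $V=(V^0\to V^1)$ be a complex of vector bundles on $\cY$, of ranks $v_0\leq v_1$, and put $\chi=v_1-v_0$. Let $\pi:\cX\to\cY$ parametrize the lines in $V^0$ which map to zero. If $\cX$ is smooth of codimension $v_1$ in $\bP(V^0)$, there is an exact triangle
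$$\det V\ox\Gamma^\chi(V)[\chi]\longrightarrow\cO_\cY\longrightarrow R\pi_*\cO_\cX .$$
\end{lemma}

\begin{proof}
On $\bP(V^0)$ the sheaf $\cO_\cX$ has a Koszul resolution with $\Lambda^i(V^1)^*(-i)$ in degree $-i$. The term $i=0$ has direct image $\cO_\cY$, and the terms $0<i<v_0$ have no direct images. For $i\geq v_0$ the only direct image is in degree $v_0-1$, and equals
$$\det V\ox\Gamma^{i-v_0}V^0\ox\Lambda^{v_1-i}V^1 .$$
The induced maps are the Koszul differentials. By (F3), the cone of $\cO_\cY\to R\pi_*\cO_\cX$ is $\det V\ox\Gamma^\chi(V)[\chi+1]$.
\end{proof}

\begin{lemma}\label{torsorlemma}
Let $V$ be a perfect complex of amplitude $[0,1]$, and let $f$ be a torsor under the corresponding vector bundle stack, locally $[V^1/V^0]$. Then $Rf_*\cO$ has an exhaustive increasing filtration with quotients $S^j(V^*[-1])$, $j\geq0$.
\end{lemma}

\begin{proof}
The \v Cech nerve of $V^1\to[V^1/V^0]$ is the simplicial vector bundle dual to the cosimplicial sheaf of $V^*[-1]$. Thus $Rf_*\cO=\bigoplus_jS^j(V^*[-1])$ for the trivial torsor. Any torsor is the fibre over $1$ of a surjective linear function on the vector bundle stack of a complex $\tilde V$, with a triangle $\cO\to\tilde V^*[-1]\to V^*[-1]$. Then $Rf_*\cO$ is the direct limit of the $S^j(\tilde V^*[-1])$ under multiplication by that function, and the successive cones are as stated.
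\end{proof}

If $V=\bH(\cV)$ for a vector bundle $\cV$, then Serre duality gives $V^*[-1]=\bH(\cV^*\ox\omega_C)$.

Finally, let $\cZ\subset\cY$ be a smooth closed substack of codimension $c$ with normal bundle $\cN$, and let $\cG$ be a perfect complex on $\cY$. The order of the pole filters the local cohomology complex of $\cG$ along $\cZ$, with quotients
\begin{equation}\label{localcoh}
\cG|_\cZ\ox\det\cN\ox\Gamma^j(\cN)[-c],\qquad j\geq0 .
\end{equation}

\section{Notation for Moduli Stacks of Bundles}

Let $S$ be a finite set of disjoint sections of $C$. Let $\cP$ be the stack of $G$-bundles on $C$ with a flag, meaning a reduction to a Borel subgroup, at each $x\in S$. In every characteristic the stack of $G$-bundles carries a line bundle $\cL$ of central charge one \cite{Fa2}. For a dominant weight $\lambda$ let $\nabla(\lambda)$ be the dual Weyl module of highest weight $\lambda$, and let $L_\lambda$ be the line bundle on the flag variety whose space of sections is $\nabla(\lambda)$ \cite{Ja}. On $\cP$ put
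$$\cM(k,\vec\mu)=\cL^k\ox\bigotimes_{x\in S}L_{\mu_x},\qquad \mu_x\in P_k^+ .$$
The classical results are the following.

\begin{theorem}\label{char0} \cite{TUY,BL,Fa1,KNR,Pa,LS,Te1}
Let $C$ have genus $g$ over an algebraically closed field of characteristic zero. Then
\begin{align}
\dim H^0(\cP,\cM(k,\vec\mu))&=N_g^{(k)}(\vec\mu),\label{V}\\
H^q(\cP,\cM(k,\vec\mu))&=0\quad\hbox{ for }q>0.\label{K}
\end{align}
\end{theorem}

For the rest of this section, and in sections seven to nine, $G$ is $SL_n$ with $n\geq1$, or $Sp_n$ with $n\geq0$ even. A point of $\cP$ is then a vector bundle $E$ of rank $n$ with a complete flag at each $x\in S$. For $Sp_n$ it has a symplectic form and the flags are self-dual. For $SL_n$ it has an isomorphism of $\det E$ with a fixed line bundle on $C$. For the sake of an induction, we allow that line bundle to be arbitrary.

The flag at $x$ defines a decreasing chain of lattices $E^a$, $a\in\bZ$, near $x$, with $E^0=E$ and $E^{a+n}=E^a(-x)$, and with each $E^a/E^{a+1}$ a line supported at $x$. For $\ba\in\bZ^S$ let $E^\ba$ be the bundle which equals $E^{a_x}$ near each $x$ and equals $E$ elsewhere. Define a line bundle on $\cP$ by
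$$\cD_\ba=\det\bH(E^\ba)^{-1}.$$
We will ignore line bundles pulled back from $R$. Then $\cD_\ba$ depends only on $\ba$ modulo $n$, because $\det E$ is fixed. If $0\leq a_x\leq r$, and we set $\lambda_0=0$, then
$$\cD_\ba=\cL\ox\bigotimes_x\det(E^0/E^{a_x})=\cM(1,(\lambda_{a_x})_{x\in S}).$$
Since all $\chtheta_i$ equal $1$, each element of $P_k^+$ is a sum of $k$ of the weights $\lambda_0,\dots,\lambda_r$. Therefore
\begin{equation}\label{product}
\cM(k,\vec\mu)=\cD_{\bc_1}\ox\cdots\ox\cD_{\bc_k}
\end{equation}
for suitable $\bc_1,\dots,\bc_k\in\bZ^S$.

Call a sheaf on $C\times\cP$ \emph{elementary} if it is one of
$$\cA,\qquad E^\ba\ox\cA,\qquad E^a/E^{a+1}\ \hbox{ at some }x\in S,$$
where $\cA$ is a coherent sheaf on $C$ which is flat over $R$. A \emph{polynomial complex of degree $b$} on $\cP$ is a tensor product
$$T=\bigotimes_iF_i^{b_i}(\bH(\cV_i)),\qquad \sum_ib_i=b,$$
where each $\cV_i$ is elementary and each $F_i$ is $\Gamma$ or $S$. By (F1) it is perfect of amplitude $[0,b]$.

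The stack $\cP$ is not quasi-compact, but it has quasi-compact open substacks whose complements have arbitrarily large codimension. So in any bounded range of degrees, the cohomology of a perfect complex of bounded amplitude may be computed on such an open substack. In particular it commutes with flat base change. Its vanishing and its finite generation may therefore be checked \'etale locally on $R$, where $C$ has as many disjoint sections as we like.

\section{The Weight Space Formula in Arbitrary Characteristic}

Here $G$ is arbitrary. Fix $\lambda,\mu,\nu\in P_k^+$. Let $e_1,\dots,e_r$ be the simple root vectors, let $e_0=f_\theta$ be a root vector for $-\theta$, and put
$$n_0=k-\mu(h_\theta),\qquad n_i=\mu(h_i)\quad(1\leq i\leq r).$$
We state the theorem of Feingold and Fredenhagen in the form conjectured by Walton.

\begin{theorem}\label{FFthm} \cite{FF}
In characteristic zero,
$$N^{(k)\nu}_{\lambda,\mu}=\dim\{v\in\nabla(\lambda)_{\nu-\mu}\ |\ e_i^{n_i+1}v=0,\ 0\leq i\leq r\}.$$
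\end{theorem}

Over other fields the right side must be written with the divided powers $e_i^{(m)}$. It then computes the space of generalized theta functions, whether or not that space has the expected dimension.

\begin{theorem}\label{FFp}
Let $C=\bP^1$ over any algebraically closed field, with the weights $\mu,\lambda,\nu^*$ placed at $0,1,\infty$. Then $H^0(\cP,\cM(k,(\mu,\lambda,\nu^*)))$ is isomorphic to
$$W_k(\lambda,\mu,\nu)=\{v\in\nabla(\lambda)_{\nu-\mu}\ |\ e_i^{(m)}v=0\hbox{ for all }m>n_i,\ 0\leq i\leq r\}.$$
\end{theorem}

\begin{proof}
Let $\cQ$ be the stack of bundles with flags at $0$ and $\infty$ only. By pushing forward we identify our space with the sections over $\cQ$ of
$$\cL^k\ox L_\mu\ox L_{\nu^*}\ox\nabla(\lambda)_1,$$
where the last factor is associated to the fibre of the bundle at $1$.

Let $B$ and $B^-$ be the opposite Borel subgroups with maximal torus $H$. Let $I\subset G[[t]]$ consist of the loops with value in $B^-$ at $0$, and let $J\subset G[t^{-1}]$ consist of those with value in $B$ at $\infty$. Then $\cQ=J\backslash G((t))/I$. By the Birkhoff decomposition its points are indexed by the affine Weyl group, with codimension equal to length \cite{Fa2}. The open point has automorphism group $H$, which acts on the three line bundles with weights $0$, $\mu$ and $-\nu$. A section over the open point is thus a vector $v\in\nabla(\lambda)_{\nu-\mu}$. As $\cQ$ is smooth, it extends to $\cQ$ exactly when it has no pole at the $r+1$ points of codimension one.

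Consider the root subgroups
$$u_0(z)=x_{-\theta}(zt^{-1}),\qquad u_i(z)=x_{\alpha_i}(z)\quad(1\leq i\leq r)$$
of $J$. The orbit of the base point of $G((t))/I$ under $u_i$ closes up to a Schubert line. Its finite points map to the open point of $\cQ$, and $z=\infty$ maps to the $i$-th point of codimension one. If our section has a pole at that point of $\cQ$, its leading coefficient there is nonzero, so its pullback to the line has a pole as well. Hence it suffices to test regularity on these lines.

On the $i$-th line, $\cL^k\ox L_\mu$ has degree $n_i$. Its $u_i$-invariant section $\sigma_i$ vanishes to order $n_i$ at $\infty$. The other two factors are trivial bundles, on which $J$ acts by evaluation at $\infty$ and at $1$. So the pullback of our section is
$$\sum_{m\geq0}z^m\sigma_i\ox e_i^{(m)}v ,$$
and this is regular at $\infty$ if and only if $e_i^{(m)}v=0$ for all $m>n_i$.
\end{proof}

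Note that one direction of this proof works over any ring. The restriction of a global section to the open point is a vector which satisfies the equations of $W_k(\lambda,\mu,\nu)$.

\section{The Main Theorem and the Torsion Primes}

We can now state our main result.

\begin{theorem}\label{main}
Let $G$ be simple and simply connected, and let $\bF$ be an algebraically closed field.
\begin{itemize}
\item[(a)] If $G$ is of type $C$ or $A$, then (\ref{V}) and (\ref{K}) hold for every smooth projective pointed curve over $\bF$, every level $k\geq0$, and all weights $\mu_x\in P_k^+$.
\item[(b)] If the characteristic of $\bF$ is a torsion prime of $G$, then both (\ref{V}) and (\ref{K}) fail on $\bP^1$ with three marked points, for some level and weights.
\end{itemize}
Thus each of (\ref{V}) and (\ref{K}) holds in all characteristics if and only if $G$ is of type $A$ or $C$.
\end{theorem}

By Theorem \ref{FFp} this has the following consequence for representations.

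\begin{corollary}\label{weightcor}
The equality $\dim W_k(\lambda,\mu,\nu)=N^{(k)\nu}_{\lambda,\mu}$ holds over all fields, for all $k$ and all $\lambda,\mu,\nu\in P_k^+$, if and only if $G$ is of type $A$ or $C$.
\end{corollary}

The proof of (a) will also show that the Verlinde bundles exist over the integers.

\begin{corollary}\label{familycor}
Let $G$ be of type $A$ or $C$, and let $(C,S)$ be a smooth pointed curve of genus $g$ over a Noetherian ring $R$. Then $H^0(\cP,\cM(k,\vec\mu))$ is a projective $R$-module of rank $N_g^{(k)}(\vec\mu)$, and its formation commutes with base change.
\end{corollary}

For $G=SL_2$ one can see Corollary \ref{weightcor} directly. Identify weights with integers, so that $\nabla(\lambda)$ consists of the binary forms of degree $\lambda$. If $\nu=\lambda+\mu-2i$ with $0\leq i\leq\lambda$, the weight space is spanned by $v=X^{\lambda-i}Y^i$. In every characteristic the last nonzero divided powers are $e_1^{(i)}v=X^\lambda$ and $e_0^{(\lambda-i)}v=Y^\lambda$. So $v$ lies in $W_k(\lambda,\mu,\nu)$ exactly when $i\leq\mu$ and $\lambda+\mu-i\leq k$, which is the usual fusion rule.

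\begin{proof}[Proof of Theorem \ref{main}(b)]
Suppose that the characteristic $p$ divides $\chtheta_j$. Take
$$k=\chtheta_j,\qquad\lambda=\theta,\qquad\mu=\nu=\lambda_j .$$
These weights lie in $P_k^+$ because $k\geq2$. We have $n_j=1$, and $n_i=0$ for every other $i$, including $i=0$.

Since $G$ is simply connected, $\bg$ is the Weyl module of highest weight $\theta$, and $h_1,\dots,h_r$ is a basis of its zero weight space. So $\nabla(\theta)=\bg^*$, and a vector $v$ of weight zero is given by the arbitrary scalars $v(h_1),\dots,v(h_r)$. For $m\geq2$ we have $e_i^{(m)}v=0$, since $m$ times a root is not a weight. The equation $e_iv=0$ means $v(h_i)=0$ if $i\neq0$, and $v(h_\theta)=0$ if $i=0$. Therefore
\begin{equation}\label{torsion}
W_k(\theta,\lambda_j,\lambda_j)=\{v\ |\ v(h_i)=0\hbox{ for }i\neq j,\ \ \chtheta_j\,v(h_j)=0\}.
\end{equation}
This space is zero in characteristic zero, so the Verlinde number is $0$ by Theorem \ref{FFthm}. It has dimension one over $\bF$, so (\ref{V}) fails by Theorem \ref{FFp}.

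If $H^1$ were zero, the nonzero section would lift to the Witt vectors of $\bF$ modulo $p^m$ for every $m$. We would get a solution of the equations in (\ref{torsion}) over that ring with $v(h_j)$ a unit. This is impossible once $p^m$ does not divide $\chtheta_j$. Hence (\ref{K}) fails too.
\end{proof}

The failure is not confined to genus zero.

\begin{theorem}\label{E8}
Let $G=E_8$, and let $C$ be any smooth projective curve over an algebraically closed field of characteristic $2$. There are three points of $C$ for which $\cM(2,(\theta,\theta,\theta))$ has a nonzero section, although its Verlinde number is $0$.
\end{theorem}

\begin{proof}
We have $P_2^+=\{0,\theta,\omega\}$, where $\theta$ and $\omega$ are the two fundamental weights with $\chtheta_j=2$. By (\ref{torsion}) the triples $(\theta,\theta,\theta)$ and $(\theta,\omega,\omega)$ have fusion coefficient zero, and so do $(\theta,0,0)$ and $(\theta,0,\omega)$. The fusion algebra is therefore graded modulo $2$, with $[\theta]$ as its only odd basis element. By (\ref{verlinde}) the Verlinde number vanishes in every genus.

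The level one Verlinde number is $1$. Lift $C$ to the Witt vectors, and scale a nonzero section of $\cL$ on the generic fibre by a suitable power of $2$. The stack is smooth with irreducible fibres, so we obtain a nonzero section $\Theta$ of $\cL$ in characteristic $2$.

Now pass to bundles with formal trivializations at finitely many points. An element $\xi\in t^{-1}\bg[[t]]$ at one of these points acts on sections of $\cL$ by a first order operator $\partial_\xi$, defined up to an additive constant. Operators at different points commute, and for regular $\xi$ the natural operator kills $\Theta$. For $\xi_1,\dots,\xi_m$ at distinct points put
$$\la\xi_1,\dots,\xi_m\ra=\partial_{\xi_1}\cdots\partial_{\xi_{m-1}}(\partial_{\xi_m}\Theta/\Theta).$$
When $m\geq2$ this is symmetric, does not depend on the constants, and depends only on the residues of the $\xi_i$. For $m=3$ it thus defines a rational section of the bundle associated to $(\bg^*)^{\ox3}$. On expanding it, the only term with denominator $\Theta^3$ is
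$$2\,(\partial_{\xi_1}\Theta)(\partial_{\xi_2}\Theta)(\partial_{\xi_3}\Theta)/\Theta^3=0 .$$
So $\Theta^2\la\cdot,\cdot,\cdot\ra$ is a regular section of $\cM(2,(\theta,\theta,\theta))$.

Suppose it is zero for all triples of points. Fix a bundle $E$ with $\Theta(E)\neq0$, and fix elements $\eta,\zeta$ at distinct points $y,z$. By Riemann--Roch there is a rational section $u$ of the adjoint bundle which has only simple poles, is regular at $y$ and $z$, and has prescribed first jets there. The vector fields given by the expansions of $u$ at $y$, at $z$ and at its poles have sum zero at $E$.

Take $u(z)=0$, and apply this sum to $\la\eta,\zeta\ra$. The poles contribute triple brackets, which vanish, and $z$ contributes nothing. Hence $\la[u,\eta],\zeta\ra=0$ at $E$. As $[\bg,\bg]=\bg$, all double brackets vanish at $E$. Next take $\zeta=f_\theta t^{-1}$ and $u=e_\theta t+\cdots$ at $z$, and apply the sum to $\la\zeta\ra$. Only $z$ contributes, and it gives the central term of $[\partial_u,\partial_\zeta]$, which is $\pm1$. This is a contradiction.
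\end{proof}

It remains to prove Theorem \ref{main}(a). We will prove the following stronger statement, which is suited to induction.

\begin{theorem}\label{strong}
Let $G$ be $SL_n$ or $Sp_n$, over a Noetherian ring $R$. Let $k\geq0$, let $\ba,\bc_0,\dots,\bc_k\in\bZ^S$, and put
$$\cM=\cD_\ba^{-1}\ox\cD_{\bc_0}\ox\cD_{\bc_1}\ox\cdots\ox\cD_{\bc_k}.$$
For every polynomial complex $T$ of degree $b$, the $R$-module $H^q(\cP,\cM\ox T)$ is finitely generated for all $q$, and is zero for $q>b$.
\end{theorem}

\section{Vanishing at level minus one}

From now on $n\geq2$. The next lemma uses the line with index $0$ from the proof of Theorem \ref{FFp}, placed at an auxiliary point of the curve.

\begin{lemma}\label{minusone}
For every $\ba$ and every polynomial complex $T$, all cohomology of $\cD_\ba^{-1}\ox T$ on $\cP$ vanishes.
\end{lemma}

\begin{proof}
First let $y$ be a section disjoint from $S$, and let $\cG$ be a quasi-coherent sheaf on $\cP$ constructed functorially from the restriction of $E$ and its flags to $C\setminus y$. We claim that $\cD_\ba^{-1}\ox\cG$ has no cohomology.

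Adding a flag at $y$ does not change the cohomology, since the structure sheaf of a flag variety is acyclic. Now forget those lattices at $y$ whose index is divisible by $n$. This map is a $\bP^1$-bundle, whose fibre is the set of lines $E^0/E^1$ in the plane $E^{-1}/E^1$. Indeed, for $SL_n$ all these lines give the same determinant. For $Sp_n$ they all give self-dual lattices, because $E^{-1}$ is dual to $E^1$ and the form is alternating. The sheaf $\cG$ is pulled back from the base of this $\bP^1$-bundle, while $\cD_\ba^{-1}$ restricts to $E^0/E^1=\cO(-1)$ on each fibre. The claim follows from the projection formula.

Let $T$ have degree $b$. After an \'etale base change, choose disjoint sections $y_0,\dots,y_{b+1}$ away from $S$. Compute each $\bH(\cV_i)$ with the affine cover
$$U_j=C\setminus\{y_l\ |\ l\neq j\},\qquad 0\leq j\leq b+1 .$$
This represents $T$ by a complex in nonnegative degrees. Expand the divided and symmetric powers of direct sums. Each term of the complex then becomes a finite direct sum of tensor products of at most $b$ factors. Each factor depends only on the restriction of $E$ to a single $U_j$, which contains only one of the $y_l$. So for each summand there is a $y_l$ lying in none of the open sets involved, and the claim applies to that summand. The hypercohomology spectral sequence gives the lemma.
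\end{proof}

\section{Bundles with a section}

Fix $\cM$ and $T$ as in Theorem \ref{strong}, and write $\bc=\bc_0$. Choose a section $y$ disjoint from $S$, and let $L=\cO_C(-dy)$ with $d$ large. The complex $V=\bH(E^\bc\ox L)$ has rank $-\chi<0$, and $\det V=\cD_\bc^{-1}$ since $\det E$ is fixed.

Let $\pi:\cX\to\cP$ parametrize the lines $\tau$ in $H^0(C,E^\bc\ox L)$. We also write $\tau$ for the tautological line bundle on $\cX$, so that we have a universal map
$$s:\tau\ox L^{-1}\longrightarrow E^\bc .$$

\begin{lemma}\label{trianglelemma}
The stack $\cX$ is smooth, and there is a long exact sequence
\begin{equation}\label{LES}
\cdots\to H^{q+\chi}(\cP,\cM\ox\cD_\bc^{-1}\ox T\ox\Gamma^\chi(V))\to H^q(\cP,\cM\ox T)\to H^q(\cX,\cM\ox T)\to\cdots
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the sheaf of sections of the adjoint bundle which preserve the flags. In every characteristic, $sl_n$ and $sp_n$ carry a nonzero vector onto the whole standard representation. So the map $\mathfrak a\to E^\bc\ox L$ given by acting on $s$ is generically surjective, and hence surjective on $H^1$. This says that the equations of $\cX$ in $\bP(V^0)$ are transversal. Now apply Lemma \ref{ENlemma} on quasi-compact open substacks of $\cP$ with complements of large codimension.
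\end{proof}

We next stratify $\cX$. At a geometric point, let $D$ be the divisor of zeros of $s$, and let $m$ be its degree. The line subbundle of $E^\bc$ generated by $s$ is
$$\ell=\tau\ox L^{-1}(D),\qquad\deg\ell=d+m .$$
For $x\in S$ let $c'_x$ be the largest integer such that $\ell\subset E^{c'_x}$ near $x$. Then $c_x\leq c'_x<c_x+n$. We call $(m,\bc')$ the \emph{type} of the point, and put
$$e=nm+\sum_{x\in S}(c'_x-c_x).$$
There are finitely many types with a given $e$.

Let $\cZ$ be the stack of the data $(E,\tau,s,D)$ of type $(m,\bc')$. On $\cZ$, the line $\ell$ induces a filtration of every $E^\ba$ by subbundles. For $Sp_n$ we include in it the orthogonal complement of $\ell$. Up to twists by divisors supported on $S$, the quotients are
$$\ell,\ E'^{\,\ba'}\quad\hbox{ for }SL_n,\qquad\qquad\ell,\ E'^{\,\ba'},\ \ell^{-1}\quad\hbox{ for }Sp_n .$$
Here $E'$ is a bundle with flags for the group $G'=SL_{n-1}$ or $Sp_{n-2}$, and $\ba'$ depends only on $\ba$ and $\bc'$. The line $E^a/E^{a+1}$ at $x$ comes from $\ell$ exactly when $a\equiv c'_x$ modulo $n$.

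Let $\cZ_0$ be the stack of the triples $(D,\tau,E')$, and let $f:\cZ\to\cZ_0$ be the natural map. Trivializing $\tau$ gives a $\mathbf G_m$-torsor $\cP'\to\cZ_0$. The stack $\cP'$ is the stack of section four for the group $G'$, with the symmetric power $C^{(m)}$ as its base. In type $A$ its fixed determinant depends on $D$.

The map $f$ is a composite of torsors as in Lemma \ref{torsorlemma}. To see this, recall that the unipotent radical of the stabilizer of a line has the graded pieces $Hom(E',\ell)$ and, for $Sp_n$ only, $\ell^2$. Recovering $E$ from its graded bundle involves the torsors belonging to $\bH$ of these pieces, with twists along $S$. Recovering the flags, in their prescribed position relative to $\ell$, then involves torsors under lines of the form $Hom(E'^a/E'^{a+1},\ell_x)$ or $\ell_x^2$. In particular $\cZ$ is smooth.

\begin{lemma}\label{normallemma}
For each $e_0$, the points with $e\leq e_0$ form an open substack of $\cX$, in which the stacks $\cZ$ with $e=e_0$ are disjoint closed substacks. The normal bundle $\cN$ of $\cZ$ fits into an exact sequence
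\begin{equation}\label{normal}
0\to\tau^{-1}\ox H^0((E^{\bc'}/\ell)\ox L|_D)\to\cN\to\tau^{-1}\ox H^0(E^\bc/E^{\bc'})\to0 .
\end{equation}
Its rank is $e-m$. Up to a line bundle from $C^{(m)}$,
$$\det\cN=\tau^{-e}\ox\cD_{\bc'}\ox\cD_\bc^{-1}.$$
\end{lemma}

\begin{proof}
The condition that $s$ factor through $E^{\bc'}(-D)$ defines a closed substack of $\cX\times C^{(m)}$, which is proper over $\cX$. Its image consists of the points of type $(m,\bc')$, at which $D$ is unique, together with points having larger $e$. This gives the openness, and shows that $\cZ$ is proper and injective over the open substack in question.

Trivialize $\tau$ locally. The deformations of $(E,s)$ are governed by the complex $\mathfrak a\to E^\bc\ox L$. If we require $s$ to factor through $E^{\bc'}(-D)$ with $D$ fixed, the second term becomes $E^{\bc'}(-D)\ox L$. Letting $D$ move adds $\cO_D(D)=\ell\ox L|_D$. So the deformations in $\cZ$ are governed by the subcomplex
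$$\mathfrak a\longrightarrow(\ell+E^{\bc'}(-D))\ox L .$$
Hence $\cZ\to\cX$ is unramified, and therefore an immersion, with
$$\cN=\tau^{-1}\ox H^0\big(E^\bc/(\ell+E^{\bc'}(-D))\ox L\big).$$
This gives (\ref{normal}), and the rank is $(n-1)m+\sum(c'_x-c_x)=e-m$. Because $\det E^{\bc'}$ is fixed, the determinant of $H^0((E^{\bc'}/\ell)\ox L|_D)$ is $\tau^{-m}$ times a line bundle from $C^{(m)}$. The determinant of $H^0(E^\bc/E^{\bc'})$ is $\cD_{\bc'}\ox\cD_\bc^{-1}$.
\end{proof}

The objects of $\cZ_0$ have a central one-parameter group of automorphisms. We normalize its weights so that $\tau$ and $\ell$ have weight $1$. Then $E'$ has weight $-1/(n-1)$ for $SL_n$, and weight $0$ for $Sp_n$. A complex of nonzero weight has no cohomology on $\cZ_0$, or on any open substack of it.

\begin{lemma}\label{Xlemma}
Let $d$ be sufficiently large.
\begin{itemize}
\item[(i)] If $k\geq1$, then $H^q(\cX,\cM\ox T)=0$ for all $q$.
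\item[(ii)] Suppose that $k=0$, and that Theorem \ref{strong} holds for $G'$ over every Noetherian ring. Then $H^q(\cX,\cM\ox T)$ is finitely generated, and is zero for $q>b$.
\end{itemize}
\end{lemma}

\begin{proof}
We compute the cohomology with supports in a stratum $\cZ$, using (\ref{localcoh}) and pushing forward along $f$. There are four factors to consider.

The first is the line bundle $\cM\ox\det\cN$. By Lemma \ref{normallemma} it equals
\begin{equation}\label{linefactor}
\tau^{-e}\ox(\cD_\ba^{-1}\ox\cD_{\bc'})\ox\cD_{\bc_1}\ox\cdots\ox\cD_{\bc_k}
\end{equation}
up to a line bundle from $C^{(m)}$, and it is pulled back from $\cZ_0$. By periodicity we may assume here that $c'_x-n<a_x\leq c'_x$. Then $\cD_\ba^{-1}\ox\cD_{\bc'}$ is the product of the lines $E^i/E^{i+1}$ with $a_x\leq i<c'_x$. None of these comes from $\ell$, so the product has weight at most $0$. By Riemann--Roch, each $\cD_{\bc_i}$ has weight $-\kappa(d+m)$ plus a term bounded independently of $d$ and of the stratum. Here $\kappa=n/(n-1)$ for $SL_n$ and $\kappa=2$ for $Sp_n$.

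The second factor is $T$. Filter its elementary sheaves as above and apply (F2). The resulting quotients are pullbacks of complexes $T_1\ox T_2$ on $\cZ_0$. Here $T_1$, of some degree $b_1\leq b$, collects the factors which come from $\ell$, and $T_2$, of degree $b-b_1$, collects the others. Since $\ell=\tau\ox\cO_C(dy+D)$, we can choose $d$ so large that the sheaves entering $T_1$ have no $H^1$, on all strata at once. By (F1), $T_1$ is then $\tau^{b_1}$ times a vector bundle from $C^{(m)}$, placed in degree $0$. The complex $T_2$ has weight at most $0$, and its pullback to $\cP'$ is polynomial for $G'$.

The third and fourth factors are the divided powers of $\cN$ and the complex $Rf_*\cO$. We use (\ref{normal}) for the former, and Lemma \ref{torsorlemma} with Serre duality for the latter. By (F2), their product is filtered by complexes $T_3$ which become polynomial for $G'$ on $\cP'$. Each sheaf entering $T_3$ contains a factor $\tau^{-1}$ or $\ell^{-1}$, and no factor of positive weight. So if $T_3$ has degree $j$, its weight is at most $-j$. Each degree $j$ occurs only finitely often.

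Thus the cohomology with supports in $\cZ$ is built from the cohomology on $\cZ_0$ of the products of (\ref{linefactor}) with $T_1\ox T_2\ox T_3$, shifted up in degree by $e-m$. The weight of such a product is at most
\begin{equation}\label{weightbound}
b_1-e-j+\sum_{i=1}^k\hbox{weight}(\cD_{\bc_i}).
\end{equation}
The products of nonzero weight may be discarded, although there are infinitely many of them. Indeed, they contribute nothing over any quasi-compact open substack of $\cZ_0$, and over such a substack cohomology commutes with direct limits.

If $k\geq1$ and $d$ is large, then (\ref{weightbound}) is negative on every stratum. This proves (i).

Now let $k=0$. A product of weight zero must satisfy
\begin{equation}\label{budget}
e+j\leq b_1 .
\end{equation}
So only finitely many strata contribute, each through finitely many products. The cohomology of one such product on $\cZ_0$ is a direct summand of its cohomology on the $\mathbf G_m$-torsor $\cP'$. On $\cP'$, up to a vector bundle from $C^{(m)}$, the product has the form
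$$\cD_{\ba'}^{-1}\ox\cD_{\bc''}\ox T_2\ox T_3 ,$$
where the two line bundles are now those of $G'$. Apply Theorem \ref{strong} for $G'$ over the affine open subsets of $C^{(m)}$. It shows that the direct images on $C^{(m)}$ are coherent, and vanish in degrees above $b-b_1+j$. Since $C^{(m)}$ is projective of relative dimension $m$, the contribution of this product is finitely generated over $R$, and lies in degrees at most
$$(e-m)+m+(b-b_1+j).$$
By (\ref{budget}) this is at most $b$, which proves (ii).
\end{proof}

\section{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{strong}]
We use induction on $n$, for all rings $R$ at once. For $SL_1$ and $Sp_0$ we have $\cP=\hbox{Spec}\,R$, and the statement follows from (F1). Let $n\geq2$, and assume the theorem for $G'$. We now use induction on $k$, for all $T$ at once, by means of the sequence (\ref{LES}). Observe that $T\ox\Gamma^\chi(V)$ is a polynomial complex of degree $b+\chi$.

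If $k=0$, then $\cM\ox\cD_\bc^{-1}=\cD_\ba^{-1}$, so the first term of (\ref{LES}) vanishes for all $q$ by Lemma \ref{minusone}. Hence $H^q(\cP,\cM\ox T)=H^q(\cX,\cM\ox T)$, and Lemma \ref{Xlemma}(ii) gives the result.

If $k\geq1$, the third term vanishes for all $q$ by Lemma \ref{Xlemma}(i). Therefore
$$H^q(\cP,\cM\ox T)\cong H^{q+\chi}(\cP,\ \cD_\ba^{-1}\ox\cD_{\bc_1}\ox\cdots\ox\cD_{\bc_k}\ox T\ox\Gamma^\chi(V)).$$
The right side is covered by the case $k-1$. It is finitely generated, and it vanishes when $q+\chi>b+\chi$.
\end{proof}

Take $T=\cO$ and $\ba=\bc_0$ in Theorem \ref{strong}. By (\ref{product}), the line bundle $\cM=\cM(k,\vec\mu)$ has finitely generated $H^0$ and no higher cohomology, over every Noetherian ring. In particular (\ref{K}) holds.

Applying this to the quotient rings of $R$, we find that $H^1(\cP,\cM\ox_RM)=0$ for every cyclic $R$-module $M$, and hence for every finitely generated one. So the functor $M\mapsto H^0(\cP,\cM\ox_RM)$ is exact on finitely generated modules. It also commutes with direct limits, since it can be computed on a quasi-compact open substack. It is therefore the tensor product with $H^0(\cP,\cM)$. It follows that $H^0(\cP,\cM)$ is flat, hence projective, and that its formation commutes with base change.

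Finally, a smooth pointed curve over an algebraically closed field $\bF$ of positive characteristic lifts to the ring of Witt vectors of $\bF$. Over that ring $H^0(\cP,\cM)$ is free, and Theorem \ref{char0} applied to the geometric generic fibre shows that its rank is $N_g^{(k)}(\vec\mu)$. Base change to $\bF$ now gives (\ref{V}). This proves Theorem \ref{main}(a) and Corollary \ref{familycor}.

\end{document}
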